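\documentclass[twoside]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}

\title{\textbf{Counting incompressible surfaces by area}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic number of isotopy classes of incompressible surfaces of genus $g\geq2$ and area at most $A$ in a closed, orientable, irreducible 3-manifold whose Seifert pieces have orientable bases. For every Riemannian metric, this number is asymptotic to a constant times $A^d$, where $d$ is an integer which can be read from the JSJ decomposition. The same is true within each mapping class group orbit.
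\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented, irreducible 3-manifold with a Riemannian metric. Its JSJ tori cut it into pieces $M_i$, each atoroidal or Seifert fibred. We assume that every Seifert piece fibres over an orientable orbifold $B_i$, which is automatic if $M$ contains no Klein bottle, and we fix these fibrations. An \emph{incompressible surface} will be a closed, embedded, two-sided surface whose components are $\pi_1$-injective and are not spheres. We count such surfaces up to isotopy, and write $a(F)$ for the infimum of area over the isotopy class of $F$. Two surfaces are \emph{of the same type} if an orientation-preserving diffeomorphism of $M$ takes one to the other. Put
\[N_g(A)=|\{F\ \text{connected and incompressible of genus }g\mid a(F)\leq A\}|.\]

On a hyperbolic surface of genus $h$ with $r$ cusps, Mirzakhani (\cite{Mirz08},\cite{Mirz16}) proved that the number of closed geodesics of a given type and length at most $L$ is asymptotic to a constant times $L^{6h-6+2r}$. The problem we consider is the corresponding one in dimension three: to find the asymptotic growth of $N_g(A)$.

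If $M$ is atoroidal, it contains only finitely many incompressible surfaces of each genus \cite{JO}. In that setting surfaces have been counted by Euler characteristic, by Dunfield, Garoufalidis and Rubinstein \cite{DGR} and more recently in \cite{Ell} and \cite{LT}. It is pointed out in \cite{DGR} that area is the more direct counterpart of length. When $M$ contains essential tori, twisting along them can produce infinitely many surfaces of one genus. Lowe, Marques and Neves \cite{LMN} recently counted these, and also immersed surfaces, in the product of a circle and a surface of genus $h$ with a product metric. They obtain $N_h(A)\sim cA^{2h}$ by comparing area with the stable norm of the surface. As far as we know, no asymptotic has been established for general metrics, or for manifolds with JSJ tori. We treat both.

To describe the exponent, let $F$ be a connected incompressible surface of genus at least 2 which meets the JSJ tori minimally. In each Seifert piece that it meets, $F$ can be made \emph{vertical} (a union of fibres) or \emph{horizontal} (transverse to the fibres). If $B_i$ has genus $h_i$, with $b_i$ boundary components and $q_i$ cone points, put $d_i=6h_i-6+2(b_i+q_i)$. Let $j(F)$ be the number of JSJ tori that $F$ meets. Let $f(F)$ be the number of \emph{fibred} pieces, meaning those $M_i$ for which $F\cap M_i$ is a non-empty union of fibres of a fibration $M_i\to S^1$. Let $\varepsilon(F)$ be $1$ if $F$ is a fibre of a fibration $M\to S^1$, and $0$ otherwise. Define
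\begin{equation}\label{eq:d}
d(F)=\sum_{F\text{ vertical in }M_i}d_i\ +\sum_{F\text{ horizontal in }M_i}2h_i\ +\ j(F)-f(F)+\varepsilon(F).
\end{equation}
This integer depends only on the type of $F$.

\begin{theorem}\label{th:type}
Let $F_0$ be a connected incompressible surface of genus at least $2$ in $M$. For every Riemannian metric on $M$, the limit
\[\lim_{A\to\infty}\frac{|\{F\ \textup{of type}\ F_0\mid a(F)\leq A\}|}{A^{d(F_0)}}\]
exists, and is positive and finite.
\end{theorem}

\begin{theorem}\label{th:genus}
Suppose that $M$ contains a connected incompressible surface of genus $g\geq2$, and let $d$ be the maximum of $d(F)$ over all such surfaces. For every Riemannian metric on $M$ there is $c>0$ such that
\[\lim_{A\to\infty}\frac{N_g(A)}{A^d}=c.\]
\end{theorem}

\begin{example}
Let $B$ have genus $h\geq1$ and one boundary component. Glue $B\times S^1$ to the exterior of a hyperbolic knot in $S^3$, matching the circle factor with the longitude. Let $F_0$ consist of two parallel Seifert surfaces of minimal genus, joined by the annulus over an essential simple arc in $B$. Then $d(F_0)$ is $6h-4$ if the knot is fibred, and $6h-3$ if it is not.
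\end{example}

\begin{remark}
By Freedman, Hass and Scott \cite{FHS}, $a(F)$ is attained by a stable minimal surface which is embedded or double covers an embedded one-sided surface. So if $H_1(M;\Z/2)=0$, Theorem \ref{th:genus} provides at least $(c+o(1))A^d$ embedded stable minimal surfaces of genus $g$ and area at most $A$.
\end{remark}

The surfaces of one type are described by arcs in the orbifolds $B_i$, together with finitely many twisting parameters. The arcs can be counted using Bell's association of curves to arcs \cite{Bell}. The difficulty is that a general metric gives no formula for the area in terms of these data. We show instead that the area is a convex function of them. The main tool is Proposition \ref{prop:compare}, which turns an inequality between actions on trees into an inequality between least areas, and which does not use the JSJ decomposition.

Section \ref{sec:background} collects what we need about trees and curves. In Section \ref{sec:surfaces} we compare areas with trees and describe surfaces by arcs. In Section \ref{sec:area} we estimate the area within an orbit, and in Section \ref{sec:count} we prove Theorems \ref{th:type} and \ref{th:genus}.

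\section{Background}\label{sec:background}

We may assume that $M$ contains an incompressible surface of genus at least 2. Then $M$ is aspherical and no piece is $T^2\times[0,1]$. Write $\Gamma=\pi_1(M)$, and let a tilde denote the preimage in the universal cover $\wt M$. By Waldhausen \cite[Section 5]{Wal}, two incompressible surfaces are isotopic if their components can be matched up by homotopies.

Some auxiliary surfaces will be one-sided. We call a closed embedded surface $F$ \emph{injective} if the boundary $2F$ of its regular neighbourhood is incompressible. For incompressible $F$ we have $a(2F)=2a(F)$, and for other injective surfaces we take this as the definition of $a(F)$.

The \emph{dual tree} $T_F$ of an injective surface has a vertex for each component of $\wt M\setminus\wt F$ and an edge of length 1 for each component of $\wt F$. The group $\Gamma$ acts on it, and $T_{2F}$ is $T_F$ with the metric doubled. An isometry $\gamma$ of a tree has a translation length $\ell(\gamma)$, attained on a subtree $\Min\gamma$. We have (see \cite{CM})
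\begin{align}
\dist(p,\gamma p)&=\ell(\gamma)+2\dist(p,\Min\gamma),\label{eq:disp}\\
\ell(\gamma\delta)&=\ell(\gamma)+\ell(\delta)+2\dist(\Min\gamma,\Min\delta)\quad\text{if }\Min\gamma\cap\Min\delta=\emptyset.\label{eq:prod}
\end{align}
Closed subtrees which meet pairwise have a common point, provided that there are finitely many of them or that one of them is bounded. This gives an equivariant extension lemma of Kirszbraun type; compare \cite{GK} for hyperbolic space.

\begin{lemma}\label{lem:extend}
Let $\Gamma$ act by isometries on a simplicial tree $T$ and on a metric space $Z$. Suppose that $o\in T$ and $z_0\in Z$ satisfy $\dist(o,\gamma o)\leq\dist(z_0,\gamma z_0)$ for all $\gamma\in\Gamma$. Then any finite union of orbits in $Z$ admits an equivariant $1$-Lipschitz map to $T$.
\end{lemma}
\begin{proof}
Start with $\rho(\gamma z_0)=\gamma o$. Suppose that $\rho$ is defined on an invariant set $Z'$, and that we wish to add the orbit of $z$. Put $c_\gamma=\dist(z,\gamma z)$. We need a point of $T$ lying in the ball of radius $\dist(z,z')$ about $\rho(z')$ for each $z'\in Z'$, and in each set $C_\gamma=\{p\mid\dist(p,\gamma p)\leq c_\gamma\}$.

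Applying the hypothesis to powers of $\gamma$ gives $\ell(\gamma)\leq c_\gamma$. So by \eqref{eq:disp}, $C_\gamma$ is the closed $\frac12(c_\gamma-\ell(\gamma))$-neighbourhood of $\Min\gamma$. Any two of the balls meet, as $\rho$ is 1-Lipschitz. Each ball meets $C_\gamma$, by \eqref{eq:disp} and the inequality $\dist(\rho(z'),\gamma\rho(z'))\leq c_\gamma+2\dist(z,z')$. If $C_\gamma$ and $C_\delta$ were disjoint, \eqref{eq:prod} would give $\ell(\gamma\delta)>c_\gamma+c_\delta\geq c_{\gamma\delta}$, which is impossible. Hence there is a common point $p$, and we set $\rho(\gamma z)=\gamma p$.
\end{proof}

Let $F$ be incompressible, and choose a point inside each edge of $T_F$, invariantly under $\Gamma$. If $\rho\colon\wt M\to T_F$ is an equivariant piecewise linear map transverse to these points, their preimage descends to a two-sided surface $\Sigma\subset M$. We call $\Sigma$ \emph{dual} to $F$.

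\begin{lemma}\label{lem:dual}
Let $\Sigma$ be dual to $F$, and let $\Sigma'$ be obtained by compressing $\Sigma$ as far as possible, in any way, and discarding spheres. Then some union of components of $\Sigma'$ is isotopic to $F$.
\end{lemma}
\begin{proof}
Compressions and the removal of spheres can be realised by changing $\rho$ (see \cite[Section 2]{Sha}), so we may assume that $\Sigma=\Sigma'$. Let $F_1$ be a component of $F$, and let $\widehat M$ be the cover with fundamental group $\pi_1(F_1)$. The compact lift of $F_1$ separates $\widehat M$ and generates $H_2(\widehat M)\cong\Z$, so both of its sides are non-compact. In particular $T_F$ has no vertex of valence one. As the quotient graph is finite, $T_F$ has no proper invariant subtree, and so $\rho$ is onto.

Thus the edges corresponding to $F_1$ give a component $K$ of $\Sigma$ with $\pi_1(K)$ conjugate into $\pi_1(F_1)$, necessarily with finite index $n$. It lifts to an embedded surface in $\widehat M$ of class $\pm n[F_1]$. This lift has intersection number zero with every loop, so it separates. It has intersection number $\pm n$ with a proper line crossing $F_1$ once, and it is connected, so $n=1$. Hence $K$ is homotopic to $F_1$. Different components of $F$ give different components of $\Sigma$, and Waldhausen's theorem applies.
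\end{proof}

Fix a finite generating set of $\Gamma$. Let $\|F\|$ be the largest translation length on $T_F$ of a generator or of a product of two generators.

\begin{lemma}\label{lem:norm}
Let $F$ be incompressible.
\begin{enumerate}
\item[(a)] Some point of $T_F$ is moved at most $\|F\|$ by every generator.
\item[(b)] $\|F\|\leq Ca(F)$, where $C$ is independent of $F$.
\item[(c)] For each $D$, only finitely many isotopy classes have $\|F\|\leq D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For generators $\gamma$, the subtrees $\{p\mid\dist(p,\gamma p)\leq\|F\|\}$ meet pairwise by \eqref{eq:disp} and \eqref{eq:prod}, which gives (a). For (b), represent $\gamma$ by the core of a solid torus $D^2\times S^1$. Almost every circle $\{x\}\times S^1$ meets $F$ at least $\ell(\gamma)$ times, and the projection to $D^2$ is Lipschitz.

For (c), fix a triangulation of $M$. Using (a), map the vertices of $\wt M$ equivariantly to vertices of $T_F$ so that the ends of each edge have images at distance $O(D+1)$. Each edge of $T_F$ then partitions the vertices of each tetrahedron, and the corresponding triangles and quadrilaterals form a normal surface dual to $F$, of weight $O(D+1)$. There are finitely many such normal surfaces. Choose a maximal compression of each, and apply Lemma \ref{lem:dual}.
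\end{proof}

Finally, we need Mirzakhani's theorem in the following form, due to Erlandsson and Souto. Here $\PMod(S)$ is the group of mapping classes preserving each boundary component of $S$.

\begin{theorem}[\cite{ES}, Theorem 8.1]\label{th:ES}
Let $S$ be a compact orientable surface of genus $h$ with $r$ boundary components, where $3h-3+r>0$. Let $\gamma_0$ be a weighted sum of essential, non-peripheral closed curves, not necessarily simple. As $L\to\infty$, the measures
\[\frac1{L^{6h-6+2r}}\sum_{\gamma\in\PMod(S)\cdot\gamma_0}\delta_{\gamma/L}\]
on the space of geodesic currents converge weak-$*$ to a positive multiple of the Thurston measure on the space $\ML(S)$ of measured laminations.
\end{theorem}

\section{Incompressible surfaces}\label{sec:surfaces}

\subsection{Relating area and trees}

The following proposition extends the familiar cut-and-paste argument for oriented surfaces (see \cite{Thu}, \cite{FHS}), with trees taking the place of homology classes. The hypothesis on Euler characteristics ensures that the surface we build needs no compressions, which could add area.

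\begin{prop}\label{prop:compare}
Let $F,F',F''$ be injective surfaces with $\chi(F'')\leq\chi(F)+\chi(F')$. Suppose that there are points $o,o',o''$ in their dual trees such that
\[\dist(o'',\gamma o'')\leq\dist(o,\gamma o)+\dist(o',\gamma o')\quad\text{for all }\gamma\in\Gamma.\]
Then $a(F'')\leq a(F)+a(F')$.
\end{prop}
\begin{proof}
By doubling, we may assume that all three surfaces are two-sided. Fix $\eta>0$, and choose transverse representatives of $F$ and $F'$ of total area less than $a(F)+a(F')+\eta$. A null-homotopic curve of $F\cap F'$ bounds a disc in each surface. If there are such discs, take one of least area, say $D\subset F$. Its interior misses $F'$, and $\partial D$ bounds a disc $D'\subset F'$ of no smaller area. Since $M$ is irreducible, replacing $D'$ by a push-off of $D$ is an isotopy of $F'$. It reduces the number of curves, and adds as little area as we like. So we may assume that all curves of $F\cap F'$ are essential. They cut $F$ and $F'$ into \emph{patches} $\sigma$ with $\chi(\sigma)\leq0$.

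Give $Z=T_F\times T_{F'}$ the $\ell^1$ metric. Each component of $\wt M\setminus(\wt F\cup\wt F')$ determines a vertex of $Z$, and components adjacent along a patch give vertices at distance 1. By Lemma \ref{lem:extend} with $z_0=(o,o')$, we can assign points of $T_{F''}$ to these components equivariantly, so that adjacent components receive points at distance at most 1.

We extend this to an equivariant map $\rho\colon\wt M\to T_{F''}$. A thin neighbourhood of $F\cup F'$ is a union of products $\sigma\times I$ and of solid tori $S^1\times I^2$ around the curves of intersection. Outside its preimage, let $\rho$ take the assigned values. On a lift of $\sigma\times I$, let $\rho$ depend only on the $I$ coordinate and run along a geodesic. On a lift of $S^1\times I^2$, use a piecewise linear map from $I^2$ to the convex hull of the four adjacent values. The stabiliser of each lift fixes the adjacent values, so these choices can be made equivariantly.

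Orient the edges of $T_{F''}$ invariantly. For almost every $\theta\in(0,1)$, the points at position $\theta$ along the edges give a surface $\Sigma_\theta$ dual to $F''$. It consists of $m_\sigma(\theta)$ parallel copies of each patch $\sigma$, together with annuli and tori in the solid tori, and $\int_0^1m_\sigma(\theta)\,d\theta\leq1$. If the neighbourhood is thin enough, we obtain
\[\int_0^1\operatorname{area}(\Sigma_\theta)\,d\theta\leq a(F)+a(F')+2\eta,\qquad
\int_0^1|\chi(\Sigma_\theta)|\,d\theta\leq|\chi(F)|+|\chi(F')|\leq|\chi(F'')|.\]

No component of $\Sigma_\theta$ is a sphere. Ignoring spheres, a compression never increases $|\chi|$, and it strictly decreases $|\chi|$ unless it is applied to a torus. Lemma \ref{lem:dual} therefore gives $|\chi(\Sigma_\theta)|\geq|\chi(F'')|$, so equality holds for almost every $\theta$. For these $\theta$ only tori can be compressed, and they become spheres. Thus $\Sigma_\theta'$ is a union of components of $\Sigma_\theta$, and $\operatorname{area}(\Sigma_\theta)\geq a(F'')$ by Lemma \ref{lem:dual}. Now integrate and let $\eta\to0$.
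\end{proof}

\subsection{Relating surfaces and arcs}

Thicken the JSJ tori to disjoint \emph{collars}, shrinking the pieces accordingly. A \emph{block} is a component of the preimage in $\wt M$ of a piece or a collar, and a \emph{wall} is a boundary plane of a block. A connected incompressible surface $F$ of genus at least 2 can be isotoped into \emph{good position} (see \cite{Hat}): it meets collars in spanning annuli, and pieces in essential surfaces, which are vertical or horizontal in Seifert pieces. By the loop theorem, $F$ then has the following property.
\begin{itemize}
\item[$(*)$] For each block $Y$, every component of $\wt F\cap Y$ is simply connected, and meets each wall in a single line or not at all.
\end{itemize}

\begin{lemma}\label{lem:walls}
Let $F$ be a closed surface satisfying $(*)$. Then $F$ is injective. For each block $Y$ and wall $E$, the trees $T_Y$ and $T_E$ dual to $\wt F\cap Y$ and $\wt F\cap E$ embed in $T_F$, and $T_E$ is a line or a point. If $E_0,\dots,E_r$ are the successive walls from $E_0$ to $E_r$, then for $p_0\in T_{E_0}$ and $p_r\in T_{E_r}$,
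\begin{equation}\label{eq:walls}
\dist(p_0,p_r)=\min\Big\{\sum_{k=1}^r\dist(p_{k-1},p_k)\ \Big|\ p_k\in T_{E_k}\text{ for }0<k<r\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $P$ be a component of $\wt F$. By $(*)$, the graph recording how the walls cut up $P$ immerses in the tree of blocks, and hence embeds in it. So $P$ is simply connected and meets each block and wall in a connected set. This gives the first assertions. The two sides of a wall $E$ determine two subtrees of $T_F$. They intersect exactly in $T_E$, because a component of $\wt F$ which meets both sides meets $E$. A geodesic from one subtree to the other thus passes through $T_E$, and \eqref{eq:walls} follows by induction.
\end{proof}

If $F$ is connected and has genus at least 2, then $T_E$ is determined by the action of $\Gamma$ on $T_F$. It is the axis of the stabiliser $\Z^2$ of $E$ if $\wt F$ meets $E$. Otherwise it is the unique fixed point of this stabiliser, since no edge is fixed by $\Z^2$. Consequently the number and slope of the curves on each JSJ torus are isotopy invariants, and so are the sets of pieces in which $F$ is vertical or horizontal. Also, if $p$ is the point given by Lemma \ref{lem:norm}(a), then \eqref{eq:disp} shows that
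\begin{equation}\label{eq:near}
\dist(p,T_E)\leq C_E\|F\|,
\end{equation}
with $C_E$ independent of $F$.

Call a piece \emph{flexible} if $F$ is vertical in it and $d_i>0$. We use three kinds of diffeomorphisms.
\begin{itemize}
\item In a flexible piece, let $S_i$ be $B_i$ with open discs about the cone points removed. Its preimage is $S_i\times S^1$, so the mapping class group of $S_i$ relative to its boundary acts on $M$. Let $H$ be the product of these groups.
\item In a piece where $F$ is horizontal, the fibres are the orbits of a circle action. Choose $2h_i$ maps $B_i\to\R/\Z$, vanishing near the boundary and the cone points, whose classes form a basis for the image of $H^1(B_i,\partial B_i)$ in $H^1(B_i)$. Here we use the integral cohomology of the underlying surface. For $u\in\Z^{2h_i}$, let $\theta_u$ be the corresponding combination, and let $\psi_u$ rotate the fibre over $x$ by $\theta_u(x)$. If $F$ meets a regular fibre $n$ times, then $\psi_u$ changes the class of $F\cap M_i$ in $H^1(M_i)$ by the pull-back of $\pm n[\theta_u]$.
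\item In a collar which $F$ meets in $k>0$ annuli, the systems of spanning annuli with the same boundary are classified by a \emph{shift} $s\in\Z$. Increasing $s$ by one moves the end of each annulus on to the next curve. A suitable twist along the torus changes $s$ by $k$.
\end{itemize}
Collect the shifts and the vectors $u$ into one parameter $y\in\Z^N$, where $N=j(F)+\sum2h_i$. The diffeomorphisms of the last two kinds are indexed by a finite-index subgroup $\Lambda\subset\Z^N$. They commute with $H$, so $\G=H\times\Lambda$ acts on isotopy classes. The group $\G$ is the same for all surfaces in the orbit $\G\cdot F$, so these orbits partition the connected incompressible surfaces of genus $g$. The next lemma is a version of the known finiteness of such surfaces up to twisting along tori (compare \cite{Joh}, \cite{JO}).

\begin{lemma}\label{lem:finite}
For each $g\geq2$ there are finitely many such orbits.
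\end{lemma}
\begin{proof}
Let $F$ be in good position. An essential annulus in a piece is vertical for some Seifert fibration of that piece. If two annuli of $F$ were adjacent across a collar, two fibrations would match along a JSJ torus, contradicting the minimality of the decomposition. So each curve of $F$ on the JSJ tori is adjacent to a component of negative Euler characteristic, and there are at most $6g-6$ such curves.

A piece which is not Seifert fibred is atoroidal and anannular, so it contains finitely many essential surfaces with $\chi\geq2-2g$ up to isotopy \cite[Corollary 2.3]{JO}. Where $F$ is vertical, it lies over a bounded number of disjoint arcs. There are finitely many such systems up to $H$ if $d_i>0$, and finitely many altogether if $d_i=0$.

Where $F$ is horizontal, its degree $n$ over $B_i$ is bounded, either by its Euler characteristic or, if it consists of annuli, by their number. The slope of $F$ on each JSJ torus now has finitely many possibilities. Indeed, this is clear unless $F$ is horizontal on both sides, and then the slope has bounded intersection with two different fibre slopes. Orient horizontal surfaces by the fibres. Two of them with the same degree and the same boundary data have classes differing by the pull-back of some $[\theta_u]$. So there are finitely many classes modulo the maps $\psi_u$. A horizontal surface is a union of fibres of a fibration over the circle, so its class determines it up to isotopy.

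The isotopies of the pieces extend over the collars, where there are finitely many shifts modulo $\Lambda$.
\end{proof}

From now on we fix $F_0$ in good position, with its group $\G$. Constants $C$ may depend on $M$, its metric, $F_0$ and our fixed choices. If $F_0$ lies in an atoroidal piece, then $\G$ is trivial and $d(F_0)=0$, so we set this case aside.

Let $B_i$ be the base of a flexible piece. Cut it along $d_i+b_i$ disjoint arcs, called \emph{edges}, into hexagons and \emph{cone cells}. A cone cell is a disc with one cone point, bounded by one edge and one segment of $\partial B_i$. We call the segments of $\partial B_i$ \emph{corners}. A system $\alpha$ of disjoint essential arcs in $S_i$, with endpoints free to move on $\partial B_i$, can be isotoped to meet the edges minimally. It is then \emph{normal}: it is made of \emph{corner arcs} parallel to corners, \emph{ends} running from a corner of a hexagon to the opposite edge, and whole components parallel to edges. Let $w_e(\alpha)$ be the number of points of $\alpha$ on the edge $e$, let $w(\alpha)$ be the vector of these numbers, and let $|\alpha|$ be their sum. The vector $w(\alpha)$ and the numbers of components parallel to each edge determine $\alpha$. We will also allow normal systems to have closed components.

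The universal cover of the orbifold $B_i$ is a tree of polygons. Its boundary lines correspond to walls, and the polygons meeting a boundary line $E$ form a line in this tree, the \emph{fan} of $E$. A lift of a normal arc or curve never returns to a polygon that it has left. If it ends on $E$, it meets the fan of $E$ only in its last polygon. In particular, the vertical surface over a normal system satisfies $(*)$.

Let $\alpha=(\alpha_i)$ be normal systems in the flexible pieces, with as many endpoints on each boundary component as $F_0$ has curves there. Number these endpoints starting from a fixed endpoint of an edge. For $y=(s,u)\in\Z^N$, let $F_{\alpha,y}$ be the surface which
\begin{itemize}
\item lies over $\alpha_i$ in each flexible piece,
\item equals $\psi_u(F_0)$ in each piece where $F_0$ is horizontal,
\item equals $F_0$ in the other pieces, and has shifts $s$ in the collars.
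\end{itemize}
It may be disconnected or one-sided, but it is injective by Lemma \ref{lem:walls}, and $\chi(F_{\alpha,y})=\chi(F_0)$. For $\lambda\in\Lambda$ we have $\lambda\cdot F_{\alpha,y}=F_{\alpha,y+\lambda}$. Since $d\psi_u$ is a rank one perturbation of size $O(|u|)$ of a bounded map, the obvious representative shows that
\begin{equation}\label{eq:upper}
a(F_{\alpha,y})\leq C(1+|\alpha|+|y|).
\end{equation}
Write $F_0=F_{\alpha_0,y_0}$. Let $\OO=\prod\OO_i$ be the orbit of $\alpha_0$ under $\prod\PMod(S_i)$, with one normal representative chosen for each element. Every surface in $\G\cdot F_0$ is of the form $F_{\alpha,y}$ with $\alpha\in\OO$.

\begin{lemma}\label{lem:alpha}
If $F=F_{\alpha,y}$ lies in $\G\cdot F_0$ with $\alpha\in\OO$, then the isotopy class of $F$ determines $\alpha$, and $|\alpha|\leq C\|F\|$.
\end{lemma}
\begin{proof}
Suppose that a lift of the edge $e$ joins the boundary lines $E$ and $E'$. By the description of the fans, the lifts of $\alpha$ which cross it are exactly those separating $E$ from $E'$, and each crosses it once. So $w_e(\alpha)=\dist(T_E,T_{E'})$. Similarly, the length of $T_E\cap T_{E'}$ determines the number of components parallel to $e$. These quantities depend only on the isotopy class of $F$, and the bound follows from \eqref{eq:near}.
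\end{proof}

\section{Area within an orbit}\label{sec:area}

\subsection{Convexity}

We first divide the arc systems into linear families. Consider one flexible piece. If a corner $c$ lies in a hexagon, between edges $e,e'$ and opposite $e''$, put $\xi_c(w)=\frac12(w_e+w_{e'}-w_{e''})$. If it lies in a cone cell with edge $e$, put $\xi_c(w)=\frac12w_e$. The coordinates $w_e$ identify $\ML(S_i)$ with the set where all $\xi_c\geq0$ and some $\xi_c$ vanishes on each component of $\partial B_i$.

Call a point of $\ML(S_i)$ \emph{generic} if all $w_e$ are positive and, on each component of $\partial B_i$, the forms $\xi_c$ which vanish at the point coincide as linear forms. Almost every point is generic for the Thurston measure. To see this, recall first that almost every lamination is filling, so that all $w_e>0$. Next, on a curve parallel to a boundary component, $\xi_c$ is $1$ if $c$ lies on that component and $0$ otherwise. So if two distinct forms vanish on one component, then $b_i+1$ independent forms vanish, and this confines the point to a subspace of dimension less than $d_i$.

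The generic set is a finite union of \emph{cells} $U$, which are relatively open convex cones of dimension $d_i$, indexed by the vanishing forms. Fix $U$, and call a corner \emph{thin} if its form vanishes on $U$. Since all $w_e>0$ on $U$, no cone cell has a thin corner and no hexagon has two. Suppose that a boundary component has $m$ thin corners and carries $k$ endpoints. Let $X_U$ be the set of integer vectors $w$ such that $\xi_c(w)=-k/2m$ for these thin corners, on every boundary component, and $\xi_c(w)\in\Z$ in each hexagon or cone cell without a thin corner. If it is non-empty, $X_U$ is a coset of a lattice in the span of $U$. Let $X_U^+$ be the subset where all $w_e$ and all the other $\xi_c$ are positive. Each $w\in X_U^+$ is the vector of a unique normal system $\alpha(w)$, possibly with closed components, which has $k/m$ ends and no corner arcs at each thin corner.

\begin{lemma}\label{lem:cell}
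Suppose that $\alpha_n\in\OO_i$, $L_n\to\infty$, and $w(\alpha_n)/L_n$ converges to a point of $U$. Then for large $n$ we have $w(\alpha_n)\in X_U^+$ and $\alpha_n=\alpha(w(\alpha_n))$.
\end{lemma}
\begin{proof}
For large $n$, all $w_e$ are positive, so no component is parallel to an edge. The number of corner arcs at $c$ differs from $\xi_c$ by a bounded amount, so every corner which is not thin has corner arcs, and hence no ends. At a thin corner with $x_c$ corner arcs and $k_c$ ends, we have $x_ck_c=0$ and $\xi_c=x_c-k_c/2$. This value is the same for all thin corners on one boundary component. If $k>0$ it is negative, so $x_c=0$ and $k_c=k/m$ at each of them. If $k=0$, then some $x_c$ vanishes because $\alpha_n$ has no closed component, and so they all do.
\end{proof}

When there are several flexible pieces, a cell will mean a product of cells, and similarly for $X_U$ and $X_U^+$. For $x=(w,y)\in X_U^+\times\Z^N$, write $F_x=F_{\alpha(w),y}$.

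The numbering of the curves on the boundary tori identifies each $T_E$ with $\R$ or with a point, in such a way that the action of $\Gamma$ on these coordinates is independent of $\alpha$ and $y$. Fix a wall $E_0$, and let $o\in T_{E_0}$ be the point with coordinate $0$. If $M$ is Seifert fibred, so that there are no walls, let $o$ be any point. The following lemma is an analogue of the convexity of length along twists on a surface \cite{Ker}.

\begin{lemma}\label{lem:convex}
Let $\gamma\in\Gamma$. The distance from $o$ to $\gamma o$ in the dual tree of $F_{\alpha,y}$ is the restriction of a convex function
\begin{enumerate}
\item[(a)] of $y$, when $\alpha$ is fixed;
\item[(b)] of $(w,y)$, when $\alpha=\alpha(w)$ with $w\in X_U^+$ for a fixed cell $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $M$ is Seifert fibred, the tree is a line and $\gamma$ translates it by an affine function of $y$. Otherwise we apply \eqref{eq:walls} to the walls from $E_0$ to $\gamma E_0$. Minimising a convex function over some of its variables gives a convex function. It is therefore enough to consider two walls $E,E'$ of one block, and to show that the distance $D(t,t')$ between the points with coordinates $t\in T_E$ and $t'\in T_{E'}$ is jointly convex in $t$, $t'$ and the parameters.

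Take two geodesics in a tree, parametrised by arc length from suitable origins and in suitable directions. The distance between their points is
\begin{equation}\label{eq:geod}
|t|+|t'|+r\qquad\text{or}\qquad\max\{|t-t'|,\ t+t'-2r,\ -t-t'\},
\end{equation}
according as they lie at distance $r$ or overlap in a segment of length $r$. Both expressions are convex in $(t,t',r)$. This deals with any block in which the surface is fixed. In a collar, the shift adds $\pm s$ to one of the coordinates. In a horizontal piece, a lift of $\psi_u$ moves each wall along the fibres by an amount linear in $u$, so it adds linear functions of $u$ to $t$ and $t'$. This proves (a).

For (b), it remains to consider a flexible piece. Let $e_1,\dots,e_m$ be the lifted edges separating the fan of $E$ from the fan of $E'$, with $m=0$ if the fans meet. Each $e_k$ determines a geodesic of length $w_{e_k}$ in $T_F$. As in Lemma \ref{lem:walls}, $D(t,t')$ is the minimum, over points on these geodesics, of a sum of distances. Each distance is between points on two members of the list $E,e_1,\dots,e_m,E'$ which meet a common polygon $Q$.

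The tree $T_Q$ dual to the arcs in $Q$ has a combinatorial type depending only on $U$. If $Q$ has no thin corner, it is a star whose legs have lengths $\xi_c(w)$. If $Q$ has a thin corner between $e$ and $e'$, it is a path made of three segments, of lengths $w_e$, a constant, and $w_{e'}$. The sides of $Q$ give fixed subpaths of $T_Q$, and distinct corners give disjoint ones. By the description of the fans, if $E$ meets $Q$ then $T_E$ meets $T_Q$ only in the subpath given by the corner $E\cap Q$. The coordinates of this subpath in $T_E$ do not depend on $w$, since the number of ends in each corner is fixed. So each distance is given by one of the expressions \eqref{eq:geod}, with $r$ and the two origins depending affinely on $w$. The constraints that the intermediate points lie in $[0,w_{e_k}]$ are also convex, and (b) follows.
\end{proof}

\begin{corollary}\label{cor:convex}
If $x$, $x+v$ and $x-v$ lie in $X_U^+\times\Z^N$, then
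\[2a(F_x)\leq a(F_{x+v})+a(F_{x-v}).\]
\end{corollary}
\begin{proof}
The three surfaces have the same Euler characteristic. By Lemma \ref{lem:convex}, Proposition \ref{prop:compare} applies with $F=F_{x+v}$, $F'=F_{x-v}$ and $F''=2F_x$.
\end{proof}

\begin{prop}\label{prop:limit}
For each cell $U$ with $X_U\neq\emptyset$, there is a continuous function $\Psi$ on $U\times\R^N$, homogeneous of degree one, with the following property. If $x_n\in X_U^+\times\Z^N$, $L_n\to\infty$ and $x_n/L_n\to\zeta\in U\times\R^N$, then $a(F_{x_n})/L_n\to\Psi(\zeta)$.
\end{prop}
\begin{proof}
The set $X=X_U\times\Z^N$ is a coset of a lattice $X_0$. Given $\zeta$, there is $r>0$ such that for large $L$, all points of $X$ within $2rL$ of $L\zeta$ lie in $X_U^+\times\Z^N$. Let $v$ belong to a fixed basis of $X_0$, and let $x\in X$ be within $rL$ of $L\zeta$. By Corollary \ref{cor:convex} and \eqref{eq:upper}, the sequence $k\mapsto a(F_{x+kv})$ is convex and takes values in $[0,CL]$ for $|k|\leq rL/|v|$. Hence $|a(F_{x+v})-a(F_x)|$ is bounded independently of $x$ and $L$. The rescaled functions $x/L\mapsto a(F_x)/L$ are therefore uniformly Lipschitz near $\zeta$.

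Now fix $x_0\in X$, and let $v\in X_0\cap(U\times\R^N)$. For large $k$, the sequence $a(F_{x_0+kv})$ is defined, convex and $O(k)$, so $a(F_{x_0+kv})/k$ converges. The rays through such vectors $v$ are dense in $U\times\R^N$. Together with the Lipschitz bound, this gives convergence at every point to a continuous limit, which is homogeneous by construction.
\end{proof}

\subsection{Lower bounds}

Some twists do not change the isotopy class of $F_0$. Let $\Lambda_0$ be its stabiliser in $\Lambda$. As $\Lambda$ is central in $\G$, this is also the stabiliser of every other surface in $\G\cdot F_0$. Choose $\Lambda_1\subset\Lambda$ such that $\Lambda_0\oplus\Lambda_1$ has finite index in $\Z^N$.

\begin{lemma}\label{lem:rank}
The rank of $\Lambda_1$ is $N-f(F_0)+\varepsilon(F_0)$.
\end{lemma}
\begin{proof}
Let $\lambda=(s,u)\in\Lambda_0$, so that there is an equivariant isometry $J$ from the tree of $F_0$ to that of $\lambda\cdot F_0$. In a horizontal piece, the fundamental group translates the axis of the fibre according to the cohomology class of the surface. This class must be unchanged, so $u=0$. If $M$ is Seifert fibred, then $f=\varepsilon=1$ and we are done.

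Otherwise, $J$ takes each $T_E$ to $T_E$. Every component of $F_0$ in a piece has boundary, so $T_Y$ is the union of the $T_E$ over the walls of $Y$. Since $u=0$, it follows that $J$ induces an equivariant automorphism $J_Y$ of $T_Y$ for each block $Y$ covering a piece $M_i$. On each line $T_E$, it commutes with a non-trivial translation, and so acts by a translation. If $J_Y$ has a fixed point, it is therefore the identity. If not, every $T_E$ is its axis, so $T_Y$ is a line on which $\pi_1(M_i)$ acts by translations. Then $M_i$ is a fibred piece by Stallings' theorem \cite{Sta}, and $J_Y$ is translation by an integer $z_i$.

In a fibred piece, there is an isotopy sliding each fibre of $F_0\cap M_i$ to the next. Extended over the collars, it changes the shifts by a vector $r_i$. Comparing the coordinates on the two walls of each collar, we get $\lambda=\sum z_ir_i$. Conversely, every integer combination of the $r_i$ which lies in $\Lambda$ is in $\Lambda_0$. So $\Lambda_0$ has the same rank as the span of the $r_i$.

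Finally, $\sum z_ir_i=0$ exactly when the translations by $z_i$ fit together to give an equivariant automorphism of $T_{F_0}$. By the argument above, a non-trivial one exists exactly when $T_{F_0}$ is a line on which $\Gamma$ acts by translations, that is, when $\varepsilon(F_0)=1$. In that case they form a group of rank one. Hence $\Lambda_0$ has rank $f(F_0)-\varepsilon(F_0)$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\alpha\in\OO$ and let $y$ lie in a fixed finite set, with $F_{\alpha,y}\in\G\cdot F_0$. Then for all $\lambda\in\Lambda_1$,
\[|\alpha|+|\lambda|\leq C\big(1+a(F_{\alpha,y+\lambda})\big).\]
\end{lemma}
\begin{proof}
First consider $\phi(\lambda)=\|\lambda\cdot F_0\|$ on $\Lambda_1$. Since $\ell(\gamma)=\lim\dist(o,\gamma^no)/n$, Lemma \ref{lem:convex}(a) shows that $\phi$ is convex along lines in $\Lambda_1$. It grows at most linearly by \eqref{eq:upper} and Lemma \ref{lem:norm}(b), so it is $\kappa$-Lipschitz for some $\kappa$. It is proper by Lemma \ref{lem:norm}(c). Let $K$ be the covering radius of $\Lambda_1$ in its span, and choose $R$ such that $\phi(v)\geq\phi(0)+\kappa K+1$ whenever $|v|\geq R$. Given $\lambda$ with $m=\lfloor|\lambda|/(R+K)\rfloor\geq1$, take $v\in\Lambda_1$ within $K$ of $\lambda/m$. Then
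\[\phi(\lambda)\geq\phi(mv)-\kappa Km\geq m\big(\phi(v)-\phi(0)-\kappa K\big)\geq m.\]
Thus $|\lambda|\leq C(1+\|\lambda\cdot F_0\|)$.

Put $F=F_{\alpha,y+\lambda}$ and $F'=\lambda\cdot F_0=F_{\alpha_0,y_0+\lambda}$. By Lemmas \ref{lem:norm}(b) and \ref{lem:alpha}, it now suffices to show that
\begin{equation}\label{eq:FF}
\|F'\|\leq C(1+|\alpha|+\|F\|).
\end{equation}
If $M$ is Seifert fibred, this follows from the Lipschitz bound. Otherwise, \eqref{eq:near} gives a point of $T_{E_0}\subset T_F$ which every generator moves by at most $C\|F\|$. Take the point of $T_{F'}$ with the same coordinate. The displacements of both points under the generators are computed by \eqref{eq:walls} from the same finite list of pairs of walls $E,E'$. Outside the flexible pieces, the corresponding functions $D(t,t')$ for $F$ and $F'$ differ by $O(1)$.

In a flexible piece, the origins of $T_E$ and $T_{E'}$ are at distance $O(1+|\alpha|)$. Moreover $T_E\cap T_{E'}$ has bounded length, since each arc of $\alpha$ has at most two lifts joining $E$ to $E'$. Hence $D(t,t')=|t|+|t'|+O(1+|\alpha|)$ for both surfaces. So the displacements differ by $O(1+|\alpha|)$, which proves \eqref{eq:FF}.
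\end{proof}

\section{Counting incompressible surfaces}\label{sec:count}

The last ingredient is the distribution of the vectors $w(\alpha)$. We obtain it by Bell's method of replacing arcs with curves. More general equidistribution results for arcs are due to Trin \cite{Trin}.

\begin{prop}\label{prop:arcs}
For each flexible piece, the measures $L^{-d_i}\sum_{\alpha\in\OO_i}\delta_{w(\alpha)/L}$ converge weak-$*$, as $L\to\infty$, to a positive multiple of the Thurston measure on $\ML(S_i)$.
\end{prop}
\begin{proof}
Following \cite[Section 3.1]{Bell}, associate to an arc $\beta$ from a boundary component $\delta_0$ to a boundary component $\delta_1$ the curve $\beta^{-1}\cdot\delta_1\cdot\beta\cdot\delta_0$, using the boundary orientations. It is essential and non-peripheral, since $S_i$ is not a pair of pants. Let $\gamma_\alpha$ be the sum of the curves associated to the components of $\alpha$. The map $\alpha\mapsto\gamma_\alpha$ is $\PMod(S_i)$-equivariant.

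If $\beta$ is normal and not parallel to an edge, the loop above crosses the edges without backtracking in the universal cover of $S_i$. Indeed, $\beta$ reaches a boundary line through an edge not incident to it, whereas the boundary loop crosses only incident edges. So the minimal intersection numbers with the edges satisfy
\begin{equation}\label{eq:double}
w(\gamma_\alpha)=2w(\alpha)+O(1).
\end{equation}
It follows that the map from $\OO_i$ to the orbit of $\gamma_\alpha$ has finite fibres. As in \cite{Bell}, equivariance shows that it is onto and that its fibres all have the same size.

Each $w_e$ extends continuously to geodesic currents. It is the mass of the set of geodesics whose endpoints are separated by a lift of $e$, and this set is compact and open. Also, in a fixed hyperbolic metric on $S_i$, the length of $\gamma_\alpha$ is $O(1+|\alpha|)$, so bounded values of $w(\alpha)/L$ confine $\gamma_\alpha/L$ to a compact set of currents. We may therefore push Theorem \ref{th:ES} forward by $w$. The result follows from \eqref{eq:double} and the homogeneity of the Thurston measure.
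\end{proof}

\begin{proof}[Proof of Theorems \ref{th:type} and \ref{th:genus}]
By Lemma \ref{lem:finite}, the surfaces of a given type or a given genus form finitely many disjoint orbits, and $d(F)$ is constant on each type. So it is enough to prove that
\[n(A)=|\{F\in\G\cdot F_0\mid a(F)\leq A\}|\]
is asymptotic to a positive multiple of $A^d$, where $d=d(F_0)$. By \eqref{eq:d} and Lemma \ref{lem:rank},
\[d=\sum_{M_i\text{ flexible}}d_i+\operatorname{rank}\Lambda_1.\]

Lemma \ref{lem:alpha} gives a $\G$-equivariant map $\G\cdot F_0\to\OO$, and $\Lambda_1$ acts freely on each of its fibres. Every $\Lambda_1$-orbit in the fibre over $\alpha$ contains a surface $F_{\alpha,y}$ with $y$ in a fixed set of representatives for $\Z^N/(\Lambda_0\oplus\Lambda_1)$. So the number $m$ of such orbits is finite. It does not depend on $\alpha$, because $H$ is transitive on $\OO$ and commutes with $\Lambda_1$. Choosing representatives $y_1(\alpha),\dots,y_m(\alpha)$, we have
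\begin{equation}\label{eq:sum}
n(A)=\sum_{k=1}^m\big|\{(\alpha,\lambda)\in\OO\times\Lambda_1\mid a(F_{\alpha,y_k(\alpha)+\lambda})\leq A\}\big|.
\end{equation}
If $d=0$, this equals $m$ for large $A$. Suppose that $d>0$, and let $V$ be the real span of $\Lambda_1$. By Proposition \ref{prop:arcs}, the measures
\[\frac1{A^d}\sum_{(\alpha,\lambda)\in\OO\times\Lambda_1}\delta_{(w(\alpha),\lambda)/A}\]
converge to a measure $\nu$, which is a positive multiple of the product of the Thurston measures with Lebesgue measure on $V$. It is homogeneous of degree $d$. By Lemma \ref{lem:lower}, the points $(w(\alpha),\lambda)/A$ counted in \eqref{eq:sum} lie in a compact set independent of $A\geq1$.

Let $\Omega$ be the union of the cells, so that $\Omega\times V$ has full measure. Every cell is approached by points $w(\alpha)/A$, so Lemma \ref{lem:cell} and Proposition \ref{prop:limit} define $\Psi$ on all of $\Omega\times V$. Since the $y_k(\alpha)$ are bounded, they also show that
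\[\frac{a(F_{\alpha,y_k(\alpha)+\lambda})}{A}\longrightarrow\Psi(\zeta)\qquad\text{whenever}\qquad\frac{(w(\alpha),\lambda)}{A}\longrightarrow\zeta\in\Omega\times V.\]
Thus each $\zeta\in\Omega\times V$ with $\Psi(\zeta)\neq1$ has a neighbourhood in which, for large $A$, the condition in \eqref{eq:sum} always holds if $\Psi(\zeta)<1$ and always fails if $\Psi(\zeta)>1$. The set $\{\Psi=1\}$ has measure zero, by the homogeneity of $\Psi$ and $\nu$. Hence
\[\lim_{A\to\infty}\frac{n(A)}{A^d}=m\cdot\nu(\{\Psi\leq1\}).\]
By \eqref{eq:upper} and Lemma \ref{lem:lower}, we have $C^{-1}|\zeta|\leq\Psi(\zeta)\leq C|\zeta|$ on $\Omega\times V$, so this limit is positive and finite.
\end{proof}

\begin{remark}
If $F_0$ is vertical over a non-orientable base, the problem involves counting arcs on a non-orientable surface, where the direct analogue of Mirzakhani's theorem fails \cite{Gen}. We have not treated that case, nor the case of tori. The question in \cite{DGR} of counting surfaces of all genera by area in a hyperbolic manifold is also not addressed here, although Proposition \ref{prop:compare} holds in that setting.
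\end{remark}

\end{document}
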